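# Beating meet-in-the-middle for every odd k-SUM, and for exact-weight paths and cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd $k$ we solve $k$-SUM in time $O(n^{\lceil k/2\rceil-\varepsilon_k})$ with $\varepsilon_k>0$. We also solve Exact-Weight-4-Path in time $O(n^{3-\varepsilon})$ and Exact-Weight-5-Cycle in time $O(n^{4-\varepsilon})$, settling both closing questions of Abboud and Lewi. Similar savings hold for all longer even paths and odd cycles. All results are unconditional.

## 1. Introduction

In $k$-SUM we are given $k$ lists of $n$ integers and ask whether one number from each list can be chosen with sum zero. In Exact-Weight-$H$ we ask whether an edge-weighted $n$-vertex graph contains a copy of $H$ with a given total weight.

### Previous results

I had no access to the literature, so attributions and claims of novelty are from memory.

* **$k$-SUM.** Meet-in-the-middle takes time $\tilde O(n^{\lceil k/2\rceil})$. Abboud and Lewi [AL] conjectured that this exponent is optimal for every $k$. Improvements were long limited to logarithmic factors, such as that of Baran, Demaine and Pătraşcu. In 2026, Alman and Vassilevska Williams [AV] gave a truly subquadratic algorithm for 3-SUM, and truly subcubic algorithms for Exact Triangle and APSP. I know of no polynomial improvement for any $k\ge4$.
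* **Subgraphs.** The best exponents I know for paths, and for cycles other than the triangle, are those of the separator algorithm in [AL]. They include $n^3$ for the four-vertex path and $n^4$ for the five-cycle. Exact Triangle reduces *to* the four-vertex path, so a faster triangle algorithm does not itself improve them.
* **3SUM-Indexing.** Two $n$-element sets $A,B$ can be stored in space $\tilde O(n^{2-\delta})$ so that membership in $A+B$ is decided in time $\tilde O(n^{3\delta})$. This is due to Golovnev–Guo–Horel–Park–Vaikuntanathan and Kopelowitz–Porat, and was refined by Dinur–Golovnev. These constructions take essentially quadratic preprocessing time.

### New results

All algorithms are randomized, and input integers have absolute value $n^{O(1)}$. The savings do not depend on the degree of this polynomial bound.

**Theorem 1.** For every odd $k\ge3$ there is $\varepsilon_k>0$ such that $k$-SUM can be solved in time $O(n^{\lceil k/2\rceil-\varepsilon_k})$.

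This is new for every odd $k\ge5$. It follows from a data structure that represents a sumset in polynomially less time than it takes to enumerate the pairs.

**Theorem 2.** For all $t\ge1$ and $\sigma>0$ there is $\varepsilon>0$ with the following property. Let $n\le s\le n^t$, and let $A,B$ be integer sets with $|A|\le s$ and $|B|\le n$. After $O(sn^{1-\varepsilon})$ preprocessing time, each query "is $z\in A+B$?" can be answered in time $O(n^\sigma)$.

Graphs require a second algorithm, which allows a different shift for every pair of sets.

**Theorem 3.** For every $t\ge1$ there is $\varepsilon>0$ with the following property. Let $n\le s\le n^t$. Given integer sets $A_1,\dots,A_n,B_1,\dots,B_n$ of size at most $s$ and integers $w_{ij}$, we can decide in time $O(sn^{2-\varepsilon})$ whether
$$(A_i+w_{ij})\cap B_j\ne\emptyset\quad\text{for some }i,j.$$

**Theorem 4.** For every integer $t\ge1$ there is $\varepsilon>0$ such that Exact-Weight-$H$ has the following time exponents.

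| Pattern $H$ | [AL] | This paper |
|---|---|---|
| path on $2t+2$ vertices | $t+2$ | $t+2-\varepsilon$ |
| cycle on $2t+3$ vertices | $t+3$ | $t+3-\varepsilon$ |
| star with $2t+1$ edges | $t+2$ | $t+2-\varepsilon$ |
| matching with $2t+1$ edges | $2t+2$ | $2t+2-\varepsilon$ |

The three-edge star and matching already follow from [AL] and [AV]. The other cases are new.

The first closing question of [AL] asks whether the five-cycle admits time $O(n^{4-\varepsilon})$, and it does. The second asks for a subcubic reduction from the four-vertex path to the three-edge star. Under their definition, our subcubic path algorithm is such a reduction, with no oracle calls.

Sections 2–4 prove Theorems 1 and 2 without using [AV]. Sections 5–7 prove Theorems 3 and 4. They use one lemma from [AV], which is proved here in full.

## 2. Preliminaries

We use a word RAM with $O(\log n)$-bit words and assume $n$ is large. The notation $\tilde O$ hides polylogarithmic factors. Standard truncation and repetition turn our expected-time, bounded-error algorithms into worst-case algorithms with error $n^{-c}$, for any constant $c$. We write $h_2$ for binary entropy.

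**Fourier transforms.** Throughout, $p$ is a constant prime and $\zeta=\exp(2\pi\mathrm i/p)$. On $\mathbb Z_p^r$, of size $N=p^r$, put
$$F(y,\chi)=\zeta^{\langle y,\chi\rangle},\qquad \hat f(\chi)=\sum_y f(y)\zeta^{-\langle y,\chi\rangle}.$$
Then $f=N^{-1}F\hat f$ and $\widehat{f*g}=\hat f\hat g$. Also $F=F_0^{\otimes r}$, where $F_0=(\zeta^{ab})_{0\le a,b<p}$. A Kronecker power of a fixed matrix can be applied one coordinate at a time, in time near-linear in its larger dimension (Yates's algorithm).

**Hashing.** A uniformly random linear map $\mathbb Z_p^\ell\to\mathbb Z_p^r$ sends a fixed nonzero vector to zero with probability $p^{-r}$.

**Rectangular multiplication [C].** For every $\eta>0$, an $m\times m^{0.17}$ matrix and an $m^{0.17}\times m$ matrix can be multiplied with $O(m^{2+\eta})$ operations, by recursively applying a fixed rational bilinear algorithm.

**Precision.** We compute integer counts by rounding complex numbers. All control flow before rounding, including the choice of stored positions, depends only on exact integer data.

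Each numerical output is computed by a division-free circuit of polylogarithmic depth. The circuit consists of constantly many stages of these kinds: Kronecker products of $O(\log n)$ fixed matrices, products, sums of polynomial length, and truncated exponential series with argument $O(\log n)$. Hence all intermediate values have modulus $n^{O(1)}$, and errors grow by a factor of at most $n^{O(1)}$ per level. Polylogarithmic precision therefore keeps the final error below $1/10$, at cost $\tilde O(1)$ per operation.

Our first lemma replaces integers by vectors, using the carry-guessing idea of [ALW]. It matters that the entire overhead falls on the *targets*.

**Lemma 5.** Fix $C\ge1$ and $\rho>0$. For every sufficiently large constant prime $p$, there are $\ell=O(\log n)$, a random map $\phi:\mathbb Z\to\mathbb Z_p^\ell$, and associated sets $\Phi(z)\subseteq\mathbb Z_p^\ell$ of size $O(n^\rho)$ such that, for polynomially bounded $a,b,z$:

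* if $a+b=z$, then $\phi(a)+\phi(b)\in\Phi(z)$;
* otherwise, this membership holds with probability at most $n^{-C}$.

Computing $\phi(a)$ takes time $\tilde O(1)$, and listing $\Phi(z)$ takes time $\tilde O(n^\rho)$.

*Proof.* Choose a random prime $P\in[n^{C+1},2n^{C+1}]$. It divides a fixed nonzero polynomially bounded integer with probability $O(\log n/n^{C+1})$.

Let $d=\lfloor p/2\rfloor$ and $\ell=\lceil\log_d(2n^{C+1})\rceil$. Let $\phi(a)$ be the vector of base-$d$ digits of $a\bmod P$. Let $\Phi(z)$ consist of all $v\in\{0,\dots,2d-2\}^\ell$ with
$$\sum_{i=0}^{\ell-1}v_id^i\in\{z\bmod P,\ (z\bmod P)+P\}.$$
Since $2d-2<p$, we have $\phi(a)+\phi(b)\in\Phi(z)$ exactly when $a+b\equiv z\pmod P$.

For either total, $v_0,\dots,v_{i-1}$ determine $v_i$ modulo $d$, which leaves at most two choices. So $\Phi(z)$ is listed by a search with at most $2^{\ell+1}=O(n^{(C+1)/\log_2d})$ leaves. It suffices that $\log_2d\ge(C+1)/\rho$. ∎

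## 3. Two properties of the Fourier matrix

Part (a) below is the known non-rigidity of these matrices [AW, DL], and its proof is in the spirit of [A, K]. Part (b) combines the same idea with trimmed Yates evaluation [BHKK].

**Lemma 6.** For every prime $p$ and $\sigma>0$ there is $\gamma>0$ such that the following hold for $N=p^r$.

**(a)** We can write $F=S+PQ$, where $S$ has at most $N^\sigma$ nonzero entries per row and $P$ has $O(N^{1-\gamma})$ columns. These matrices can be constructed in time $\tilde O(N^3)$.

**(b)** Given $X,Y\subseteq\mathbb Z_p^r$ and a vector $x$ supported on $X$, we can compute $Fx$ on $Y$ in time
$$\tilde O\big(N^{1-\gamma}+(|X|+|Y|)N^\sigma\big).$$

*Proof.* The leading principal minors of $F_0$ are nonzero Vandermonde determinants. Thus $F_0=L_0U_0$, with $L_0$ lower triangular and $U_0$ upper triangular. Put $L=L_0^{\otimes r}$ and $U=U_0^{\otimes r}$, so that $F=LU$. Order $\{0,\dots,p-1\}^r$ coordinatewise. Both $L(a,b)$ and $U(b,a)$ vanish unless $b\le a$.

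Write $|a|=\sum_i a_i$ and $\mu=(p-1)r/2$. Choose $\delta>0$ so small that
$$\binom{r+\lfloor2\delta r\rfloor}{r}\le\big(e(1+1/(2\delta))\big)^{2\delta r}\le 2^{\sigma r/2}\le N^{\sigma/2}.\tag{1}$$
The left side counts the nonnegative integer vectors of length $r$ with sum at most $2\delta r$.

Call $a$ *typical* if $\big||a|-\mu\big|\le\delta r$. By Hoeffding's inequality, at most $2N^{1-\gamma}$ strings are atypical, where $\gamma=2\delta^2/(p^2\ln p)$.

**(a)** Let $\Pi$ be the diagonal projection onto typical strings, and set $S=(\Pi L\Pi)(\Pi U\Pi)$. By (1), each factor has at most $N^{\sigma/2}$ nonzero entries per row. Moreover,
$$F-S=(I-\Pi)F+\Pi L(I-\Pi)U+\Pi L\Pi U(I-\Pi).$$
Each summand factors explicitly through the atypical coordinates. This gives $PQ$, with inner dimension at most $6N^{1-\gamma}$.

**(b)** First suppose $|a|\le\mu$ for every $a\in X\cup Y$. Let ${\downarrow}X$ be the set of strings lying below some member of $X$. If $b\le a\in X$ and $b$ is typical, then $|a|-|b|\le\delta r$. Hence
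$$|{\downarrow}X|\le2N^{1-\gamma}+|X|N^{\sigma/2},$$
and likewise for ${\downarrow}Y$. Both sets can be listed in near-linear time by repeatedly decrementing coordinates.

Apply $U_0$ to $x$ one coordinate at a time. Every intermediate vector is supported on ${\downarrow}X$. Then apply $L_0$ one coordinate at a time, keeping only the entries in ${\downarrow}Y$. This is valid because each such entry depends only on earlier entries in ${\downarrow}Y$. The total time is $\tilde O(|{\downarrow}X|+|{\downarrow}Y|)$.

In general, reversing every digit by $a_i\mapsto p-1-a_i$ changes $|a|$ to $2\mu-|a|$. Split each of $X$ and $Y$ according to whether $|a|\le\mu$. Treat the four pairs of parts separately, reversing the row or column order of $F_0$ as needed. The leading minors of the reordered matrix are still Vandermonde determinants up to nonzero factors, so the same argument applies. ∎

## 4. Sumsets and odd k-SUM

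We split each set into $m$ parts, which gives $m^2$ convolutions of total length $\Theta(sn)$. We cannot afford to compute them. Instead, we apply Lemma 6(a) to one small block of coordinates at a time. The low-rank terms are tabulated for all $m^2$ pairs together by matrix multiplication, and the sparse terms are evaluated at query time.

### Proof of Theorem 2

Assume $\sigma\le1$. Apply Lemma 5 with $C=t+2$ and $\rho=\sigma/10$, which fixes $p$. With error probability at most $1/n$, a query $z$ then reduces to $O(n^{\sigma/10})$ membership queries in $\phi(A)+\phi(B)$.

**Splitting and hashing.** Put
$$m=\lceil n^{\sigma/10}\rceil,\qquad u=\lceil500(t+1)/\sigma\rceil.$$
Split $\phi(A)$ evenly into $A^1,\dots,A^m$, and $\phi(B)$ evenly into $B^1,\dots,B^m$. Let $q=p^r$ be the least power of $p$ with
$$N:=q^u\ge2\lceil s/m\rceil\lceil n/m\rceil.$$
Since $p$ and $u$ are constants,
$$N=\Theta(sn/m^2),\qquad n^{1/u}\le q\le m^{1/40}.$$

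Choose a random linear map $R:\mathbb Z_p^\ell\to(\mathbb Z_p^r)^u$. Let $f_i(y)$ and $g_j(y)$ count the elements of $A^i$ and $B^j$ that map to $y$.

If $v\in A^i+B^j$, then $(f_i*g_j)(Rv)>0$. Otherwise this count has expectation at most $1/2$, so it is zero with probability at least $1/2$. We use $O(\log n)$ independent maps, and accept $v$ if some pair $(i,j)$ has a positive count under all of them.

It remains to support point queries to all the convolutions $f_i*g_j$ for one map $R$.

**Decomposition.** Let $F$ be the $q\times q$ Fourier matrix and put $x_{ij}=\hat f_i\hat g_j$. Then $f_i*g_j=N^{-1}F^{\otimes u}x_{ij}$.

Apply Lemma 6(a) with sparsity exponent $\sigma'=\sigma/(10(t+1))$. This gives $F=S+PQ$, with inner dimension $q'=O(q^{1-\gamma})$. By telescoping,
$$F^{\otimes u}=S^{\otimes u}+\sum_{h=1}^u S^{\otimes(h-1)}\otimes PQ\otimes F^{\otimes(u-h)}.$$
Define vectors of length $Nq'/q$ by
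$$T_{hij}=\big(I^{\otimes(h-1)}\otimes Q\otimes F^{\otimes(u-h)}\big)x_{ij}.$$
Then
$$N(f_i*g_j)=S^{\otimes u}x_{ij}+\sum_{h=1}^u\big(S^{\otimes(h-1)}\otimes P\otimes I^{\otimes(u-h)}\big)T_{hij}.\tag{2}$$

**Preprocessing.** Construct $S,P,Q$, and compute and store all $\hat f_i$ and $\hat g_j$. This takes time $\tilde O(mN)$.

We next compute all $T_{hij}$ without forming the $x_{ij}$. Fix $h$, a row $a$ of $Q$, and all blocks of $\chi=(\chi_1,\dots,\chi_u)$ except $\chi_h$. The $m^2$ numbers
$$\sum_{\chi_h}\big(Q(a,\chi_h)\hat f_i(\chi)\big)\,\hat g_j(\chi),\qquad i,j\in[m],$$
are the entries of an $m\times q$ by $q\times m$ matrix product. Since $m^{\Omega(1)}\le q\le m^{1/40}$, rectangular multiplication computes them in time $\tilde O(m^2q^{\gamma/2})$.

There are $uNq'/q=O(Nq^{-\gamma})$ such products. Afterwards, Yates's algorithm applies $F^{\otimes(u-h)}$ in time near-linear in the table size. The total preprocessing time is
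$$\tilde O\big(mN+m^2Nq^{-\gamma/2}\big)=\tilde O\big(sn(m^{-1}+q^{-\gamma/2})\big)=O(sn^{1-\varepsilon})$$
for some $\varepsilon>0$.

**Queries.** An entry of $x_{ij}$ is a product of two stored numbers. Each matrix in (2) has at most $N^{\sigma'}q'$ nonzero entries per row. So one convolution entry costs $\tilde O(N^{\sigma'}q)$, and the original query costs
$$\tilde O\big(n^{\sigma/10}\cdot m^2\cdot N^{\sigma'}q\big)=O(n^\sigma).$$
Here we used $m^2=O(n^{\sigma/5})$, $N^{\sigma'}=O(n^{\sigma/10})$ and $q\le m$. ∎

### Proof of Theorem 1

Let $k=2t+1$. Let $A$ be the set of sums from the first $t$ lists, and let $B$ be the next list. Apply Theorem 2 with $s=n^t$ and $\sigma=1/2$. Query the negative of every sum from the last $t$ lists. The total time is
$$O(n^{t+1-\varepsilon}+n^{t+1/2}).\qquad∎$$

## 5. Two further tools

### Selected entries of a thin matrix product

The next lemma and its proof method are due to Alman and Vassilevska Williams [AV], building on Schönhage [S] and Coppersmith [C]. I reconstruct the proof so that nothing depends on my recollection of their statement.

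**Lemma 7.** For every $\sigma>0$ there is $\gamma>0$ with the following property. Let $\Delta$ be a power of four and $N_1,N_2\ge\Delta^{33}$. Given an $N_1\times\Delta$ matrix $X$ and a $\Delta\times N_2$ matrix $Y$, we can preprocess in time $\tilde O(N_1N_2\Delta^{-\gamma})$ and then compute any entry of $XY$ in time $\tilde O(\Delta^\sigma)$.

*Proof.* **The identity.** Take *outer* variables $x_a,y_b$ for $a,b\in[3]$, and *inner* variables $u_{ab},v_{ab}$ for $a,b\in[2]$. Extend $u$ and $v$ to $3\times3$ arrays by
$$u_{a3}=0,\quad u_{3b}=-u_{1b}-u_{2b},\qquad v_{3b}=0,\quad v_{a3}=-v_{a1}-v_{a2}.$$
Define the bilinear forms
$$P_{ab}=(x_a+u_{ab})(y_b+v_{ab}),\quad P_0=-\Big(\sum_a x_a\Big)\Big(\sum_b y_b\Big),\quad P_*=\sum_{a,b\le2}u_{ab}v_{ab}.$$
The columns of $u$ and the rows of $v$ sum to zero, so
$$P_*=P_0+\sum_{a,b\le3}P_{ab}.\tag{3}$$

Write $\Delta=4^m$ and $L=19m$. For a word $\tau$ of length $L$ over $[3]^2\cup\{0,*\}$, let $P_\tau=\bigotimes_iP_{\tau_i}$. This is a bilinear form in two arrays $f,g$, indexed by words over the seven left and seven right variables respectively.

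Suppose $f$ and $g$ are supported on words with exactly $m$ inner variables. For an $m$-set $T\subseteq[L]$, the entries whose inner positions are $T$ form matrices $f_T$ and $g_T$, of sizes $3^{L-m}\times\Delta$ and $\Delta\times3^{L-m}$. If $\tau$ has stars on $T$ and pairs $(a_i,b_i)$ elsewhere, then
$$P_\tau(f,g)=(f_Tg_T)(a,b).\tag{4}$$
Indeed, the stars force both words to be inner on $T$, and hence outer elsewhere. The only outer–outer monomial of $P_{ab}$ is $x_ay_b$.

**Tiling.** Put $M=\binom Lm9^{L-m}$ and $K=\lfloor\binom Lm^{1/2}\rfloor$. Assign distinct $m$-sets $T_{\alpha\beta}$ to the pairs $(\alpha,\beta)\in[K]^2$.

Divide the rows of $X$ and the columns of $Y$ into bands, each made of $K$ blocks of $3^{L-m}$ rows or columns, padding with zeros. For a row band, let $f_{T_{\alpha\beta}}$ be its block $\alpha$. For a column band, let $g_{T_{\alpha\beta}}$ be its block $\beta$. Set all other entries to zero. There are $O(N_1N_2/M)$ pairs of bands, and each entry of $XY$ has the form (4) for one of them.

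For each band, use Yates's algorithm to evaluate the $10^L$ linear forms that occur in the star-free $P_\tau$. Since $10^L\le\Delta^{32}$, the total cost is $\tilde O((N_1+N_2)\Delta^{32})=\tilde O(N_1N_2/\Delta)$. Any star-free $P_\tau(f,g)$ now costs one multiplication.

**Tables.** Fix $\theta\in(0,1/2)$ and let $h=\lfloor\theta m\rfloor$. A *box* is a word with at most $m-h$ symbols from $\{0,*\}$, in which every zero precedes every star.

Let $M_j=\binom Lj9^{L-j}$. For $1\le j\le m$ we have $M_{j-1}/M_j=9j/(L-j+1)\le1/2$. So the number of boxes is
$$\sum_{j\le m-h}(j+1)M_j\le2(m+1)2^{-h}M.$$
Expanding the leftmost star of a box by (3) gives ten boxes with fewer stars. Dynamic programming therefore evaluates all boxes, for all pairs of bands, in time $\tilde O(N_1N_22^{-h})=\tilde O(N_1N_2\Delta^{-\theta/2})$.

**Queries.** Starting from the word in (4), repeatedly expand the leftmost star. Stop a branch when no star remains, or when $h$ stars have been replaced by pairs, in which case the word is a box. The number of terminal words is at most
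$$\sum_{j\le h}\binom mj9^j\le2^{h_2(\theta)m}9^{\theta m}.$$
This is at most $\Delta^\sigma$ for small enough $\theta$. Take $\gamma=\theta/2$. ∎

### An approximate decomposition that is uniform in p

The next lemma is an approximate analogue of the polynomial method of [AW]. We need its saving $\kappa$ to be independent of $p$, so that it can outweigh the overhead of Lemma 5.

**Lemma 8.** For every $\lambda\in(0,1)$ there are $\kappa\in(0,1/2)$ and $p_0$ such that the following holds for all primes $p\ge p_0$ and $N=p^r$. There are an index set $\mathcal T$ with $|\mathcal T|\le N^\lambda$ and matrices $U,V,E$ with
$$\Big|\zeta^{-\langle\chi,w\rangle}-\sum_{T\in\mathcal T}U(\chi,T)V(T,w)-E(\chi,w)\Big|\le N^{-2}\qquad(\chi,w\in\mathbb Z_p^r).$$
The matrix $E$ is supported on at most $2N^{2-\kappa}$ *exceptional pairs*.

We can compute $U$ in time $\tilde O(N^{1+\lambda})$, and an entry of $V$ in time $\tilde O(1)$. If $w$ belongs to $e_w$ exceptional pairs, we can list them with their values in time $\tilde O(\sqrt N+e_w)$.

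*Proof.* Write each coordinate of $w$ in binary. This uses $L=r\lceil\log_2p\rceil$ bits in total, where $N\le2^L\le N^2$.

If $x_j$ is the bit of value $2^b$ in coordinate $a$, put $s_j=2x_j-1\in\{\pm1\}$, and let $\theta_j\in[0,1)$ be the fractional part of $-2^b\chi_a/p$. Then
$$\zeta^{-\langle\chi,w\rangle}=\exp\Big(\pi\mathrm i\sum_j\theta_j\Big)\exp(\pi\mathrm i\psi),\qquad \psi=\sum_js_j\theta_j.$$

Choose a rational $\beta\in(0,1/2)$ with $2h_2(\beta)\le\lambda$. Replace $\exp(\pi\mathrm i\psi)$ by its Taylor polynomial of degree less than $g=\lceil\beta L\rceil$, and expand using $s_j^2=1$. The result is $\sum_TU(\chi,T)V(T,w)$, where
$$\mathcal T=\{T\subseteq[L]:|T|\le\beta L\},\qquad V(T,w)=\prod_{j\in T}s_j.$$
We have $|\mathcal T|\le2^{h_2(\beta)L}\le N^\lambda$. Horner's rule computes a row of $U$ in time $\tilde O(|\mathcal T|)$.

Choose a rational $\delta>0$ with $e\pi\delta/\beta\le2^{-2/\beta}$. Call $(\chi,w)$ exceptional if $|\psi|>\delta L$, which is an exact rational test. On exceptional pairs let $E$ be the approximation error, and elsewhere let $E=0$. On a nonexceptional pair the error is at most
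$$(\pi\delta L)^g/g!\le(e\pi\delta/\beta)^g\le2^{-2L}\le N^{-2}.$$

For fixed $\chi$, Hoeffding's inequality bounds the number of exceptional sign vectors by
$$2\cdot2^L\exp(-\delta^2L/2)\le2N^{1+1/\log_2p-\delta^2/2}.$$
Distinct $w$ have distinct sign vectors. So we may take $\kappa=\delta^2/4$ and $p_0=2^{4/\delta^2}$.

Finally, for fixed $w$, we have $\psi=\psi_1+\psi_2$, where each summand depends on half of the coordinates of $\chi$. Tabulate and sort the $O(\sqrt N)$ values of each. Binary search then lists the pairs with $|\psi_1+\psi_2|>\delta L$ in the stated time. ∎

## 6. Shifted intersections: proof of Theorem 3

**Parameters.** Make the following choices in order.

1. Put $\lambda=1/(100(t+1))$, and take $\kappa$ and $p_0$ from Lemma 8.
2. Put $\rho=\min(\kappa/3,1/200)$ and $D=\lceil n^{2\rho}\rceil$.
3. Choose a prime $p\ge p_0$ large enough for Lemma 5 with this $\rho$ and $C=2t+3$.
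4. Let $N=p^r$ be the least power of $p$ with $N\ge2sD$.
5. Let $\Delta$ be the largest power of four not exceeding $n^{1/33}$.

For large $n$,
$$N=\Theta(sD),\qquad n\le N\le n^{t+1},\qquad DN^\lambda\le2n^{1/50}\le\Delta.$$

**Reduction to counting.** Put $A_i'=\phi(A_i)$ and $B_j'=\bigcup_{z\in B_j}\Phi(z)$. Then
$$|B_j'|=O(sn^\rho)=O(Nn^{-\rho}).\tag{5}$$
It suffices to decide whether $A_i'+\phi(w_{ij})$ meets $B_j'$ for some $i,j$. A union bound over at most $n^2s^2$ tuples shows that this changes the answer with probability at most $1/n$.

Partition the indices $i$ into $\lceil n/D\rceil$ groups of size at most $D$, and fix a group $I$. Choose a random linear map $R:\mathbb Z_p^\ell\to\mathbb Z_p^r$ and an independent uniform $\xi\in\mathbb Z_p^r$. Let $f_i(y)$ count the elements of $A_i'$ that $R$ maps to $y$. Define
$$v_{ij}=R\phi(w_{ij})+\xi,\qquad C_j(y)=\sum_{i\in I}f_i(y-v_{ij}).$$

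If $z\in A_i'+\phi(w_{ij})$ for some $i\in I$, then $C_j(Rz+\xi)>0$. Otherwise this count has expectation at most $Ds/N\le1/2$. So $O(\log n)$ independent repetitions distinguish the two cases for all $j$ and $z\in B_j'$, with high probability.

We will evaluate every $C_j$ on $Y_j:=RB_j'+\xi$ in total expected time $\tilde O(Nn^{1-\eta})$, for a constant $\eta>0$. Over all groups this costs
$$\tilde O\big((n/D)Nn^{1-\eta}\big)=\tilde O(sn^{2-\eta}),$$
which proves the theorem.

**Splitting the count.** We have $\hat C_j(\chi)=\sum_{i\in I}\hat f_i(\chi)\zeta^{-\langle\chi,v_{ij}\rangle}$. Using Lemma 8, define
$$X_{i,T}=N^{-1}F\big(\hat f_i\cdot U(\cdot,T)\big),\qquad x_j(\chi)=\sum_{i\in I}\hat f_i(\chi)E(\chi,v_{ij}).$$
Since $|\hat f_i|\le s$, Fourier inversion gives
$$\Big|C_j(y)-\sum_{i\in I,\,T\in\mathcal T}X_{i,T}(y)V(T,v_{ij})-N^{-1}(Fx_j)(y)\Big|\le\frac{Ds}{N^2}<\frac14.\tag{6}$$
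It therefore suffices to evaluate the two subtracted terms for $y\in Y_j$, add them, and round.

**The low-rank term.** Computing $U$, all $\hat f_i$, all $X_{i,T}$ and all $V(T,v_{ij})$ takes time $\tilde O(N\Delta)$.

The sum in (6) is entry $(y,j)$ of a matrix product with outer dimensions $N$ and $n$, and inner dimension at most $D|\mathcal T|\le\Delta$. Both outer dimensions are at least $\Delta^{33}$. Apply Lemma 7 with query exponent $\rho$, and let $\gamma_1$ be its saving. By (5), preprocessing and all queries together cost
$$\tilde O\big(Nn\Delta^{-\gamma_1}+n\cdot Nn^{-\rho}\Delta^\rho\big)=\tilde O\big(Nn^{1-\gamma_1/33}+Nn^{1-\rho/2}\big).$$

**The sparse term.** Because of $\xi$, each $v_{ij}$ is uniform. It therefore belongs to at most $2N^{1-\kappa}$ exceptional pairs in expectation. Up to logarithmic factors, the expected time to list $x_j$ and the expected length of that list are both
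$$O(DN^{1-\kappa})=O(Nn^{2\rho-\kappa})=O(Nn^{-\rho}).$$

Thus both the input $x_j$ and the requested output set $Y_j$ are sparse. Apply Lemma 6(b) with exponent $\rho/(2(t+1))$, and let $\gamma_2$ be its saving. Summed over $j$, the expected cost is
$$\tilde O\big(nN^{1-\gamma_2}+n\cdot Nn^{-\rho}\cdot n^{\rho/2}\big)=\tilde O\big(Nn^{1-\gamma_2}+Nn^{1-\rho/2}\big).$$

Taking $\eta=\min(\gamma_1/33,\gamma_2,\rho/2)$ completes the proof. ∎

## 7. Exact-weight subgraphs: proof of Theorem 4

Color the vertices of the input graph independently and uniformly with the vertices of $H$, as in [AYZ, AL]. A fixed copy of $H$ is colored correctly with constant probability. So it suffices to find a correctly colored copy, whose vertices are automatically distinct. Give missing edges a weight so large that no copy using one can reach the target $W$.

**Proposition 9.** Suppose $V(H)$ is partitioned into $S,X,\{b\},\{c\},Y$ with $|X|=|Y|=t\ge1$. Suppose no edge joins $X$ to $Y\cup\{c\}$, and no edge joins $Y$ to $b$. Then Exact-Weight-$H$ can be solved in time $O(n^{|S|+t+2-\varepsilon})$ for some $\varepsilon>0$.

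*Proof.* Enumerate the at most $n^{|S|}$ images of $S$. Given one, define the following for each vertex $i$ of color $b$ and each vertex $j$ of color $c$.

* $A_i$ contains, for each image of $X$, the total weight of the edges meeting $X$ when $b$ maps to $i$.
* $B_j$ contains, for each image of $Y$, the value $W$ minus the total weight of the edges meeting $Y$ when $c$ maps to $j$.
* $w_{ij}$ is the total weight of the edges inside $S\cup\{b,c\}$.

By the hypotheses, these quantities are well defined and count each edge of $H$ exactly once. A copy of weight $W$ extends the chosen image of $S$ exactly when some $A_i+w_{ij}$ meets $B_j$. The instance takes time $\tilde O(n^{t+1})$ to build, and Theorem 3 with $s=n^t$ solves it in time $O(n^{t+2-\varepsilon})$. ∎

The four rows of Theorem 4 follow.

* **Path on $2t+2$ vertices.** Use Proposition 9 with $S=\emptyset$ and with $b,c$ the two middle vertices.
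* **Cycle on $2t+3$ vertices.** Put one vertex in $S$ and split the remaining path in the same way.
* **Star with $2t+1$ edges.** For each image of the center, solve one $(2t+1)$-SUM instance with lists of size at most $n$, using Theorem 1.
* **Matching with $2t+1$ edges.** Solve one $(2t+1)$-SUM instance with lists of size at most $n^2$. ∎

## 8. Limitations

The savings are fixed positive constants, but they are very small and I have not optimized them. The algorithms apply to integer inputs, not real inputs.

The method gives no improvement for even $k$. It relies on one side of meet-in-the-middle being polynomially larger than the other, so that the larger side can be kept implicit. The $k$-SUM Conjecture of [AL] thus fails for every odd $k$, while even $k\ge4$ remains open.
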